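\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\diam}{diam}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{The space $C[0,1]$ is not determined by its Lipschitz structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every separable $L_1$-predual with nonseparable dual is Lipschitz isomorphic to $C[0,1]$. This applies to the Gurari\u{\i} space, which is not isomorphic to a complemented subspace of any $C(K)$ space. Hence $C[0,1]$ is determined neither by its Lipschitz structure nor by its uniform structure. The result comes from a factor theorem: $M\times C[0,1]$ is Lipschitz isomorphic to $C[0,1]$ whenever $M$ is a complete, separable and finitely hyperconvex metric space. As further applications we obtain Lipschitz isomorphic separable Banach spaces without isomorphic ultrapowers, and a Lipschitz splitting theorem for pairs in which the subspace is a separable $L_1$-predual.
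\end{abstract}

\maketitle

\section{Introduction}

Recall that two metric spaces are \emph{Lipschitz isomorphic} if there is a Lipschitz bijection between them with Lipschitz inverse. A Banach space $X$ is \emph{determined by its Lipschitz structure} if every Banach space Lipschitz isomorphic to $X$ is linearly isomorphic to $X$. The spaces $\ell_p$ and $L_p$ have this property for $1<p<\infty$, by the work of Heinrich and Mankiewicz \cite{HM}, and so does $c_0$, by a theorem of Godefroy, Kalton and Lancien \cite{GKL}. The case of $C[0,1]$ is recorded as open in \cite[Table 1]{GLZ}, for Lipschitz isomorphisms as well as for uniform homeomorphisms.

The first examples of spaces not determined by their Lipschitz structure, due to Aharoni and Lindenstrauss \cite{AL}, are nonseparable. They come from a quotient map that has a Lipschitz lifting but no linear one, and Godefroy and Kalton \cite{GK} proved that this cannot happen for separable spaces. Ch\'avez-Dom\'{\i}nguez \cite[Sec.~6]{CD} showed, using an example of Johnson, that their linearization theorem fails when the lifting must also respect a subspace. Separable spaces that are Lipschitz isomorphic but not linearly isomorphic were constructed only recently, in preprints of OpenAI \cite{OAI1,OAI2}; see also Tanaka \cite{Tanaka}. Those spaces are built for the purpose. Closer to our setting, Kalton \cite{Kalton} found two non-isomorphic separable $\mathcal L_\infty$-spaces that are equivalent in the weaker sense of having Lipschitz isomorphic nets.

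We show here that $C[0,1]$ itself is a counterexample. A \emph{Lindenstrauss space} is a Banach space whose dual is isometric to an $L_1$-space.

\begin{theorem}\label{thm-main}
Let $X$ be a separable Lindenstrauss space.
\begin{enumerate}[(a)]
\item $X\oplus C[0,1]$ is Lipschitz isomorphic to $C[0,1]$.
\item $X$ is Lipschitz isomorphic to $C[0,1]$ if and only if $X^*$ is nonseparable.
\end{enumerate}
\end{theorem}

In particular the Gurari\u{\i} space $\G$ is Lipschitz isomorphic to $C[0,1]$. By a theorem of Benyamini and Lindenstrauss \cite{BL72}, $\G$ is not isomorphic to a complemented subspace of any $C(K)$ space, so both questions about $C[0,1]$ have negative answers (Corollary \ref{cor-Gurarii}). The two spaces do not even have isomorphic ultrapowers. We make no use of \cite{OAI1,OAI2} or of their methods.

Part (a) is a special case of Theorem \ref{thm-factor}, which says that $C[0,1]$ absorbs every complete separable metric space whose balls have the finite binary intersection property. It can be seen as a Lipschitz counterpart, for this class of spaces, of Toru\'nczyk's theorem that complete separable absolute retracts are topological factors of $\ell_2$ \cite{Torunczyk}.

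The proof passes through the Urysohn space $\U$, which Uspenskij \cite{Uspenskij} showed to be homeomorphic to $\ell_2$. In Section \ref{sec-factors} we prove the absorption property for $\U$, by constructing suitable translation-invariant metrics. Sections \ref{sec-histories} and \ref{sec-remetrize} transfer it to $C[0,1]$, by building an equivalent metric on that space one point at a time. The difficulty there is to keep the distortion from growing with the number of steps. The last section contains the main theorem and its consequences, including a splitting theorem respecting subspaces.

\section{Notation and preliminaries}

All Banach spaces are real, all metric spaces are nonempty, and $\N=\{0,1,2,\dots\}$. We write $M\sim N$ if $M$ and $N$ are Lipschitz isomorphic. A product of two metric spaces carries the sum of the metrics.

\begin{definition}
A metric space $(M,d)$ is \emph{finitely hyperconvex} if, whenever $x_1,\dots,x_n\in M$ and $r_1,\dots,r_n>0$ satisfy $d(x_i,x_j)\le r_i+r_j$ for all $i,j$, there is $x\in M$ with $d(x,x_i)\le r_i$ for all $i$.
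\end{definition}

A Banach space is finitely hyperconvex if and only if it is a Lindenstrauss space \cite[Chap.~VI]{Lindenstrauss}.

A \emph{Kat\v{e}tov function} on a metric space $(A,d)$ is a function $\kappa:A\to(0,\infty)$ with
$$
|\kappa(a)-\kappa(b)|\le d(a,b)\le\kappa(a)+\kappa(b)\qquad(a,b\in A).
$$
These are the possible distance functions from a new point. If $A$ is a nonempty finite subset of a metric space $N$, then
$$
\hat\kappa(u)=\min_{a\in A}\big(\kappa(a)+d(a,u)\big)
$$
is a Kat\v{e}tov function on $N$ extending $\kappa$. A point $u\in N$ \emph{realizes} $\kappa$ if $d(u,a)=\kappa(a)$ for all $a\in A$.

Up to isometry, the Urysohn space $\U$ is the only complete separable metric space in which every Kat\v{e}tov function on a finite subset is realized up to an arbitrarily small error; see \cite{Melleray}. We use this in the following standard form.

\begin{lemma}\label{lemma-Urysohn}
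Let $D$ be a countable dense subset of a complete metric space $N$. If every rational-valued Kat\v{e}tov function on a finite subset of $D$ is realized in $N$, then $N$ is isometric to $\U$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a Kat\v{e}tov function on a finite set $A\subset N$, and take a finite set $A'\subset D$ close to $A$. For small $s>0$, the function $(1-s)\hat\kappa+s(1+\diam A')$ satisfies the Kat\v{e}tov inequalities strictly at distinct points of $A'$. It is therefore a limit of rational-valued Kat\v{e}tov functions on $A'$. Realizing these, we realize $\kappa$ up to an arbitrarily small error.
\end{proof}

\section{Lipschitz factors of the Urysohn space}\label{sec-factors}

The idea of building $\U$ from an invariant metric on a group is due to Cameron and Vershik \cite{CV}; see also \cite{Niemiec,Doucha-groups}. Copies of $\U$ equipped with a generic Lipschitz map were studied by Doucha \cite{Doucha}. The next proof combines the two ideas: we add one orbit at a time, and keep an equivariant $1$-Lipschitz map onto the acting group.

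\begin{theorem}\label{thm-Urysohn-factor}
If $M$ is a complete, separable and finitely hyperconvex metric space, then $M\times\U\sim\U$.
\end{theorem}

\begin{proof}
Regard $M$ as a subset of a Banach space $X$, with $0\in M$. For $u=(x,i)\in X\times\N$ and $v\in X$, write $\pi(u)=x$ and $u+v=(x+v,i)$. We construct a metric $d$ on $X\times\N$ such that
\begin{enumerate}[(i)]
\item $d(u+v,u'+v)=d(u,u')$ for all $u,u'\in X\times\N$ and $v\in X$;
\item $d\big((x,i),(x',i')\big)\ge\n{x-x'}$, with equality when $i=i'$.
\end{enumerate}

Suppose that $d$ has been defined on $X_n=X\times\{0,\dots,n\}$, and let $\kappa$ be a Kat\v{e}tov function on a finite set $A\subset M\times\{0,\dots,n\}$. By (ii), $\n{\pi(a)-\pi(b)}\le\kappa(a)+\kappa(b)$ for $a,b\in A$. Hence there is $x_0\in M$ with $\n{x_0-\pi(a)}\le\kappa(a)$ for all $a\in A$. If $\pi(A)=\{0\}$ we choose $x_0=0$. By (ii) again, $\hat\kappa(u)\ge\n{\pi(u)-x_0}$ for all $u\in X_n$. Define
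$$
d\big((x,n+1),(x',n+1)\big)=\n{x-x'},\qquad
d\big((x,n+1),u\big)=\hat\kappa(u+x_0-x)\quad(u\in X_n).
$$
Then (i) and (ii) continue to hold. The triangle inequalities involving one new point hold because $u\mapsto\hat\kappa(u+x_0-x)$ is a Kat\v{e}tov function on $X_n$. Those involving two new points read
$$
|\hat\kappa(u+x_0-x)-\hat\kappa(u+x_0-x')|\le\n{x-x'}\le\hat\kappa(u+x_0-x)+\hat\kappa(u+x_0-x').
$$
The first holds because $\hat\kappa$ is $1$-Lipschitz, and the second because its right-hand side is at least $\n{\pi(u)-x}+\n{\pi(u)-x'}$. So $d$ is a metric on $X_{n+1}$, and the point $(x_0,n+1)$ realizes $\kappa$.

Let $D\ni0$ be a countable dense subset of $M$. List all positive rational-valued functions on nonempty finite subsets of $D\times\N$, each of them infinitely often. Go through the list, and perform the step above whenever the current function is a Kat\v{e}tov function on a subset of the space built so far. By Lemma \ref{lemma-Urysohn}, the completions of $(M\times\N,d)$ and of $(\{0\}\times\N,d)$ are both isometric to $\U$.

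Put $d_0(i,i')=d((0,i),(0,i'))$. For $u=(x,i)$ and $u'=(x',i')$, properties (i) and (ii) give $|d(u,u')-d_0(i,i')|\le\n{x-x'}\le d(u,u')$. Therefore
$$
d(u,u')\le\n{x-x'}+d_0(i,i')\le3d(u,u'),
$$
and we finish by passing to completions.
\end{proof}

\section{Histories and descent}\label{sec-histories}

Throughout this section and the next we use the constants
\begin{gather*}
\eta=10^{-6},\qquad \gamma=\eta/1000,\qquad \Gamma=16/\eta,\\
\theta=\eta^3,\qquad \eps=\theta^2/10,\qquad L=(1+\theta^{-1})/\eps.
\end{gather*}
Let $Q=[-1,1]^{\N}$ and $\CC=\{f\in C(Q):f(0)=0\}$. By Milutin's theorem $C(Q)$ is isomorphic to $C[0,1]$ (see \cite[Chap.~4]{AK}). Since $C[0,1]$ is isomorphic to its hyperplanes, $\CC$ is isomorphic to $C[0,1]$ as well. The functions in $\CC$ that depend on finitely many coordinates form a dense subspace $\CC_0$. We put $\Omega=\{\pm\delta_t:t\in Q\}\subset\CC^*$, and note that $\Omega$ contains the zero functional $\delta_0$.

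Let $F_n=\{0,\dots,n\}$. Given $p_0,\dots,p_n\in\CC_0$, we write
$$
\sigma(a,b)=\n{p_a-p_b},\qquad \omega(a)=\omega(p_a)\qquad(a,b\in F_n,\ \omega\in\Omega).
$$
Thus each $\omega\in\Omega$ is a $1$-Lipschitz function for the pseudometric $\sigma$.

We will define a second metric $\rho$ on the indices by alternating two kinds of steps. At a \emph{free} step the new $\rho$-distances are given and we choose the function. At a \emph{prescribed} step the function is given and we choose the distances. The following definition records the outcome of finitely many steps.

\begin{definition}
A \emph{history} on $F_n$ consists of functions $p_0=0,p_1,\dots,p_n\in\CC_0$, a metric $\rho$ on $F_n$, and a labeling of each of $1,\dots,n$ as free or prescribed, such that:
\begin{enumerate}
\item[(H1)] $\sigma\le\rho$.
\item[(H2)] If $i$ is prescribed and $a<i$, there is $b<i$ with
$$
\rho(i,a)=\rho(i,b)+\rho(b,a)\qquad\text{and}\qquad\sigma(i,b)\le\eps\rho(i,b).
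$$
We call such a $b$ a \emph{step from $i$ towards $a$}.
\item[(H3)] If $i$ is free, $\omega\in\Omega$, and $v\in\R$ satisfies $|v-\omega(a)|\le\rho(i,a)$ for all $a<i$, then some $\omega'\in\Omega$ agrees with $\omega$ on $F_{i-1}$ and has $\omega'(i)=v$.
\end{enumerate}
\end{definition}

For the rest of this section we fix a history on $F_n$. A function $k:F_i\to\R$ should be thought of as a family of balls with centers $p_a$ and radii $k(a)$. The next relation describes how the last ball may be traded for earlier ones.

\begin{definition}
Let $1\le i\le n$, $k:F_i\to\R$ and $k':F_{i-1}\to\R$. We write $k'\prec k$ if $k'\le k$ on $F_{i-1}$ and, in addition,
\begin{enumerate}[(a)]
\item if $i$ is free, then $k'(a)\le k(i)+\rho(i,a)$ for every $a<i$;
\item if $i$ is prescribed, then $k'(b)+\sigma(i,b)\le k(i)$ for some $b<i$.
\end{enumerate}
\end{definition}

This relation is preserved if we decrease $k'$, increase $k$, or add the same constant to both. When $i$ is free and $k$ is $1$-Lipschitz for $\rho$, we have $k|_{F_{i-1}}\prec k$.

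Fix $j<n$. Starting from $\delta_0$ and applying (H3) successively at the free indices after $j$, we find $\zeta\in\Omega$ such that
\begin{equation}\label{eq-zeta}
\zeta=0\text{ on }F_j,\qquad \zeta(i)=\min_{a<i}\big(\zeta(a)+\rho(i,a)\big)\text{ for every free }i>j.
\end{equation}
Note that $\zeta\le\sigma(\cdot,F_j)$. Using this with $j=i-1$, we get
\begin{equation}\label{eq-free-far}
\sigma(i,F_{i-1})=\rho(i,F_{i-1})\qquad\text{for every free }i.
\end{equation}

A \emph{route} is a decreasing sequence of indices formed as follows. From a free $i>j$ we move to an index attaining the minimum in \eqref{eq-zeta}. From a prescribed $i>j$ we take a step towards some earlier index. Consider a route from $a$ to $a'$, and let $\ell$ and $\beta$ be the total $\rho$-lengths of its moves from free and from prescribed indices, respectively. Its $\rho$-length is $\ell+\beta$, its $\sigma$-length is at most $\ell+\eps\beta$, and
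\begin{equation}\label{eq-route-zeta}
\zeta(a)-\zeta(a')\ge\ell-\eps\beta .
\end{equation}
If all steps from prescribed indices are towards the same $q$, we say that the route is \emph{aimed at $q$}. In that case
\begin{equation}\label{eq-route-aimed}
\rho(a',q)+\beta\le\rho(a,q)+\ell .
\end{equation}
From any $a$, follow a route aimed at a $\rho$-nearest point of $F_j$ until it enters $F_j$. Then $\beta\le\rho(a,F_j)+\ell$, so \eqref{eq-route-zeta} shows that
\begin{equation}\label{eq-Z}
Z:=\zeta+\eps\rho(\cdot,F_j)\ge0 .
\end{equation}

The following lemma produces chains for $\prec$ by moving an auxiliary center back through the history.

\begin{lemma}\label{lemma-potential}
Let $j$ and $Z$ be as above, let $y\in F_j$, and let $\chi:F_n\to[0,\infty)$ be $1$-Lipschitz for $\rho$. For $u,a\in F_n$ put
\begin{align*}
W(u)&=\sigma(u,y)+4Z(u)+\theta^2\rho(u,y),\\
H(u,a)&=\theta\rho(u,a)+(1-\theta)\big(\rho(u,a)-\chi(u)\big)_+,\\
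P(u,a)&=W(u)+H(u,a).
\end{align*}
Define $P_i:F_i\to\R$ by $P_i(a)=\min_{u\in F_i}P(u,a)$. Then $P_{i-1}\prec P_i$ for $j<i\le n$.
\end{lemma}

\begin{proof}
Suppose that $i$ is free. Let $u<i$ attain the minimum in \eqref{eq-zeta}, and put $t=\rho(i,u)$. Then $Z(u)\le Z(i)-(1-\eps)t$, so $W(u)\le W(i)-2t$. Also $H(u,a)\le H(i,a)+2t$ for every $a$. Thus $P(u,\cdot)\le P(i,\cdot)$, and $P_i$ extends $P_{i-1}$. Since $P_i$ is $1$-Lipschitz for $\rho$, we get $P_{i-1}\prec P_i$.

Suppose that $i$ is prescribed. For any step $b$ from $i$, with $t=\rho(i,b)$, we have $\sigma(i,b)\le\eps t$ and $|Z(i)-Z(b)|\le2\eps t$. Hence
\begin{equation}\label{eq-nine}
\sigma(b,y)+4Z(b)\le\sigma(i,y)+4Z(i)+9\eps t .
\end{equation}
Given $a<i$, take the step towards $a$. Then $\rho(b,a)=\rho(i,a)-t$ and $\chi(b)\ge\chi(i)-t$, so $H(b,a)\le H(i,a)-\theta t$. It follows that
$$
P(b,a)\le P(i,a)+(9\eps+\theta^2-\theta)t\le P(i,a).
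$$
This proves that $P_{i-1}\le P_i$ on $F_{i-1}$.

Now let $P_i(i)=P(u,i)$ with $u\in F_i$. If $u<i$, the step towards $u$ gives $P(u,b)\le P(u,i)-\theta t$. If $u=i$, the step towards $y$ and \eqref{eq-nine} give
$$
P(b,b)=W(b)\le W(i)+9\eps t-\theta^2t=P(i,i)-\eps t .
$$
In both cases $P_{i-1}(b)+\sigma(i,b)\le P_i(i)$.
\end{proof}

We come to the main estimate. The balls that constrain a free point can be traded for earlier and earlier ones, with no loss of more than a fixed factor in their size, until they all contain a common ball centered at an earlier point.

\begin{proposition}\label{prop-descent}
Suppose that $n$ is free, and put $\alpha_i=\rho(n,F_i)$ for $i<n$. There are $j<n$, $y\in F_j$ and functions $k_i:F_i\to\R$, for $j\le i<n$, such that:
\begin{enumerate}[(a)]
\item $k_{n-1}\le\rho(n,\cdot)$, and $k_{i-1}\prec k_i$ for $j<i<n$;
\item $k_i\ge\max\big\{\gamma\alpha_i,\ \sigma(n,\cdot)-\Gamma\alpha_i,\ \theta^2(\rho(n,\cdot)-\Gamma\alpha_i)\big\}$ for $j\le i<n$;
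\item $\rho(n,y)\le\Gamma\alpha_j$ and $k_j\ge\sigma(\cdot,y)+\gamma\alpha_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $i<n$, let $r_i$ be the least integer power of $2$ with $r_i\ge\alpha_i$, and let $q_i$ be the least index with $\rho(n,q_i)\le r_i$. Then $q_i\in F_i$ and $r_i<2\alpha_i$. Either $r_{i-1}=r_i$ and $q_{i-1}=q_i$, or $r_{i-1}\ge2r_i$. In both cases
\begin{equation}\label{eq-nested}
\rho(q_i,q_{i-1})+3r_i\le3r_{i-1}.
\end{equation}
So the functions $h_i=\rho(\cdot,q_i)-3r_i$ satisfy
$$
h_{i-1}\le h_i,\qquad \rho(n,\cdot)-8\alpha_i\le h_i\le\rho(n,\cdot).
$$

Put $\varphi_i=\sigma(n,F_i)$. For $h:F_n\to\R$ define
$$
\Psi h=\max\big\{h,\ (1-\theta)\sigma(n,\cdot)+\theta h\big\}.
$$
The operation $\Psi$ is monotone, and we need two further facts about it.

\smallskip
\emph{Fact 1.} Let $h$ be $1$-Lipschitz for $\rho$, and let $i\ge1$. If $i$ is prescribed, assume that $h(b)\le h(i)-2\theta\rho(i,b)$ for some step $b$ from $i$. Then $(\Psi h)|_{F_{i-1}}\prec(\Psi h)|_{F_i}$.

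Indeed, $\Psi h$ is $1$-Lipschitz for $\rho$, and in the prescribed case
$$
\Psi h(i)-\Psi h(b)\ge(2\theta^2-\eps)\rho(i,b)\ge\sigma(i,b).
$$
Fact 1 applies to $h_{i-1}$ at $i$, using a step towards $q_{i-1}$.

\smallskip
\emph{Fact 2.} If $\varphi_i\ge\eta\alpha_i$ and $\rho(n,\cdot)-\Gamma\alpha_i\le h\le\rho(n,\cdot)$, then on $F_i$ the function $\Psi h$ satisfies (b), and $\eta\alpha_i/2\le\Psi h\le\rho(n,\cdot)$.

Indeed, by (H1) we have $\Psi h\ge\sigma(n,\cdot)-\theta\Gamma\alpha_i\ge\eta\alpha_i/2$ on $F_i$. The remaining lower bound follows from $\Psi h\ge\max\{h,0\}$, and the upper bound follows from (H1).

\smallskip
Call $i<n$ a \emph{jump} if $i=0$, or if $i$ is prescribed and $\alpha_{i-1}\ge100\alpha_i$. Let $j<n$ be the largest index which is a jump or satisfies $\varphi_j<\eta\alpha_j$. Thus
\begin{equation}\label{eq-after-j}
\varphi_i\ge\eta\alpha_i\ \text{ and $i$ is not a jump}\qquad(j<i<n).
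\end{equation}

\smallskip
\noindent\textbf{Case 1: $\varphi_j\ge\eta\alpha_j$.} Then $j$ is a jump, so $\rho(n,j)=\alpha_j$. Take $y=j$ and $k_i=(\Psi h_i)|_{F_i}$. Facts 1 and 2 give (a) and (b), and (b) gives the second inequality of (c) at the point $j$. For $a<j$, let $b$ be a step from $j$ towards $a$. Then $t=\rho(j,b)\ge\alpha_{j-1}-\alpha_j\ge99\alpha_j$, and
$$
\rho(j,a)=t+\rho(b,a)\ge\sigma(j,a)+(1-\eps)t.
$$
Therefore $k_j(a)\ge h_j(a)\ge\rho(j,a)-9\alpha_j\ge\sigma(j,a)+\alpha_j$, which proves (c).

\smallskip
\noindent\textbf{Case 2: $\varphi_j<\eta\alpha_j$.} The statement is invariant under multiplying $\rho$ and all the $p_a$ by the same positive number, so we assume that $\alpha_j=1$. By \eqref{eq-free-far}, $\alpha_{n-1}=\varphi_{n-1}\le\varphi_j<\eta$. Let $m$ be the least index with $\alpha_m\le1-40\eta$. Then $j<m<n$, $\alpha_{m-1}>1-40\eta$ and $\rho(n,m)=\alpha_m$.

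We claim that $\alpha_m\ge1/200$. Otherwise $\alpha_{m-1}\ge100\alpha_m$, so $m$ is free by \eqref{eq-after-j}. Then \eqref{eq-free-far} gives
$$
\varphi_j\ge\varphi_{m-1}\ge\rho(m,F_{m-1})-\alpha_m\ge\alpha_{m-1}-2\alpha_m>\eta,
$$
a contradiction.

\smallskip
\emph{Step 1: the choice of $y$.} Take $\zeta$ and $Z$ as in \eqref{eq-zeta} and \eqref{eq-Z} for the present $j$, and pick $q\in F_j$ with $\rho(n,q)=1$. From $n$, follow a route aimed at $m$ until it enters $F_m$, at a point $c$. From $c$, follow a route aimed at $q$ until it enters $F_j$, at a point $y$. Let $\ell_1,\beta_1$ and $\ell_2,\beta_2$ be the lengths associated with the two parts, and put $\ell=\ell_1+\ell_2$ and $\beta=\beta_1+\beta_2$.

By \eqref{eq-route-aimed}, $\rho(c,m)+\beta_1\le\alpha_m+\ell_1$. On the other hand $\alpha_m\le\rho(n,c)\le\ell_1+\beta_1$. Hence
$$
\rho(c,m)\le2\ell_1,\qquad\beta_1\le1+\ell_1,\qquad\beta_2\le\rho(c,q)+\ell_2\le2+2\ell_1+\ell_2 .
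$$
So $\beta\le3+3\ell$. By \eqref{eq-route-zeta}, $\ell-\eps\beta\le\zeta(n)\le\varphi_j<\eta$. It follows that $\ell\le\eta+4\eps$ and $\beta\le4$. Thus the whole route has $\rho$-length at most $5$, we have $\rho(c,m)\le3\eta$, and every point $a$ of the route satisfies
\begin{equation}\label{eq-on-route}
\sigma(n,a)+\sigma(a,y)\le\eta+8\eps .
\end{equation}

We next show that
\begin{equation}\label{eq-c-close}
\sigma(c,y)\le43\eta^2 .
\end{equation}
Let $a<m$ be a point of the route. Either $a=y$, or $j<a\le m-1$ and \eqref{eq-after-j} gives $\sigma(n,a)\ge\varphi_{m-1}\ge\eta-40\eta^2$. In both cases $\sigma(a,y)\le40\eta^2+8\eps$, by \eqref{eq-on-route}. This proves \eqref{eq-c-close} if $c<m$.

If $c=m$, let $a<m$ be the next point of the route. When $m$ is prescribed, $\sigma(m,a)\le\eps\beta\le4\eps$ and \eqref{eq-c-close} follows. When $m$ is free, $\rho(m,a)\le\ell\le2\eta$, so $\alpha_m\ge\alpha_{m-1}-2\eta\ge1-42\eta$. Then $\sigma(n,m)\ge\varphi_m\ge\eta-42\eta^2$, and \eqref{eq-on-route} gives \eqref{eq-c-close} again.

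\smallskip
\emph{Step 2: the functions $k_i$ for $m\le i<n$.} Define
$$
g=\big(\tfrac12+\theta\big)\big(\rho(\cdot,m)-\alpha_m\big)+\big(\tfrac12-\theta\big)\rho(n,\cdot)-\eta .
$$
Then $g$ is $1$-Lipschitz for $\rho$, and $\rho(n,\cdot)-2\le g\le\rho(n,\cdot)-\eta$. Fact 1 applies to $g$ at every $i>m$, using a step towards $m$. For $m\le i<n$ put
$$
k_i=\begin{cases}(\Psi h_i)|_{F_i}&\text{if }8\alpha_i\le\eta,\\ (\Psi g)|_{F_i}&\text{if }8\alpha_i>\eta.\end{cases}
$$
In the first case $g\le h_i$, and in the second $\Gamma\alpha_i>2$. Since $\alpha_i$ is nonincreasing in $i$, Facts 1 and 2 give (a) and (b) in this range.

As $\alpha_m\ge1/200$, we have $k_m=(\Psi g)|_{F_m}$. For $a\in F_m$ write $d=\rho(a,m)$ and $e=\rho(n,a)$. Then $d-\alpha_m-e\ge-2$, so Fact 2 and the definition of $g$ yield
\begin{equation}\label{eq-km}
k_m(a)\ge\max\Big\{\frac{\eta}{400},\ \frac{d+e-\alpha_m}{2}-2\eta\Big\}.
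\end{equation}

\smallskip
\emph{Step 3: the functions $k_i$ for $j\le i<m$.} Apply Lemma \ref{lemma-potential} with $\chi=\min\{\rho(\cdot,F_j),1\}$, and put $k_i=\gamma+P_i$ for $j\le i<m$. Then $k_{i-1}\prec k_i$ for $j<i<m$. Since $Z\ge0$ and $H(u,a)\ge\max\{\theta\rho(u,a),\rho(u,a)-1\}$, we have
$$
P(u,a)\ge\max\big\{\theta^2\rho(a,y),\ \sigma(a,y)-1\big\}.
$$
This gives (b), because $1/2\le\alpha_i\le1$ in this range and $\sigma(n,y)\le\rho(n,y)\le5$. For $u\in F_j$ we have $H(u,a)=\rho(u,a)$. Hence $P_j\ge\sigma(\cdot,y)$, which gives (c).

\smallskip
\emph{Step 4: the relation $k_{m-1}\prec k_m$.} By Lemma \ref{lemma-potential}, it suffices to prove that $\gamma+P_m\le k_m$. The same lemma shows that $P_m\le P_n$ on $F_m$. So we may bound $P_m(a)$ by either $P(n,a)$ or $P(c,a)$.

By Step 1 we have $\sigma(n,y)\le2\eta$, $Z(n)\le2\eta$ and $Z(c)\le\sigma(c,y)+5\eps\le44\eta^2$. Moreover $\chi(n)=1$, $\chi(c)\ge1-\alpha_m-3\eta$, and $H(u,a)\le\theta+(\rho(u,a)-\chi(u))_+$. With $a\in F_m$ and $d,e$ as in Step 2, we obtain
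\begin{align}
P_m(a)&\le P(n,a)\le11\eta+(e-1)_+,\label{eq-from-n}\\
P_m(a)&\le P(c,a)\le300\eta^2+(d+\alpha_m-1+6\eta)_+.\label{eq-from-c}
\end{align}

If $d+\alpha_m-1+6\eta\le0$, then \eqref{eq-from-c} gives $\gamma+P_m(a)\le\gamma+300\eta^2\le\eta/400\le k_m(a)$. Assume from now on that $d+\alpha_m-1+6\eta>0$, so that $d\ge34\eta$.

If $e\le1$, then $P_m(a)\le11\eta$ by \eqref{eq-from-n}. Since $e\ge\alpha_m$, \eqref{eq-km} gives $k_m(a)\ge15\eta$, which suffices.

If $e>1$, we average \eqref{eq-from-n} and \eqref{eq-from-c} and use \eqref{eq-km}:
$$
P_m(a)\le\frac{d+e-\alpha_m}{2}-(1-\alpha_m)+9\eta\le k_m(a)-29\eta .
$$
This completes the proof.
\end{proof}

\section{Remetrizing $C[0,1]$}\label{sec-remetrize}

We want to extend histories indefinitely while keeping $\rho\le L\sigma$. To do so we carry a stronger inequality through the induction. It concerns not only the points already chosen, but also the families of balls in which later free points may have to be placed.

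\begin{definition}
Fix a history. The \emph{tests of order $i$} are defined by recursion on $i$. They are the pairs $(k,q)$, with $k:F_i\to\R$ and $q\in F_i$, that satisfy
\begin{equation}\label{eq-shape}
k\ge\rho(\cdot,q)/L\qquad\text{and}\qquad k\ge\sigma(\cdot,q)-\theta^{-1}\min k,
\end{equation}
and at least one of the following:
\begin{enumerate}
\item[(T1)] $k\ge\sigma(\cdot,y)+\rho(y,q)/L$ for some $y\in F_i$;
\item[(T2)] $i\ge1$ and $k_0+\rho(q,q_0)/L\prec k$ for some test $(k_0,q_0)$ of order $i-1$.
\end{enumerate}
In case (T2) we say that $(k,q)$ is \emph{derived} from $(k_0,q_0)$.

For $\omega\in\Omega$ put $k[\omega]=\min_{a\in F_i}(\omega(a)+k(a))$. Two tests $(k,q)$ and $(k',q')$ of the same order are \emph{compatible} if
$$
k[\omega]+k'[-\omega]\ge\rho(q,q')/L\qquad\text{for some }\omega\in\Omega.
$$
A history on $F_n$ is \emph{consistent} if any two tests of order $n$, not necessarily distinct, are compatible.
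\end{definition}

The history on $F_0$ is consistent. For $y\in F_n$ the pair $\tau_y=(\rho(\cdot,y),y)$ is a test of order $n$, and $\rho(\cdot,y)[\omega]=\omega(y)$. Compatibility of these tests shows that
\begin{equation}\label{eq-bilip}
\sigma\le\rho\le L\sigma\qquad\text{in every consistent history.}
\end{equation}

\begin{lemma}\label{lemma-propagation}
Consider a history on $F_n$, $n\ge1$, whose restriction to $F_{n-1}$ is consistent.
\begin{enumerate}[(a)]
\item Any two derived tests of order $n$ are compatible.
\item If $\tau_n$ is compatible with every derived test of order $n$, then the history is consistent.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(k,q)$ and $(k',q')$ be derived from $(k_0,q_0)$ and $(k_0',q_0')$, and let $\omega$ witness the compatibility of the latter two. By the triangle inequality there are numbers $A,A'$ with
$$
A\le k_0[\omega]+\frac{\rho(q,q_0)}L,\qquad A'\le k_0'[-\omega]+\frac{\rho(q',q_0')}L,\qquad A+A'=\frac{\rho(q,q')}L.
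$$

Suppose that $n$ is prescribed. Since $\omega(n)\ge\omega(b)-\sigma(n,b)$ for all $b$, the definition of $\prec$ gives
\begin{equation}\label{eq-prescribed-monotone}
k[\omega]\ge k_0[\omega]+\rho(q,q_0)/L,
\end{equation}
and this holds for every element of $\Omega$. So $k[\omega]\ge A$, and likewise $k'[-\omega]\ge A'$.

Suppose that $n$ is free. Put
$$
v_-=\max_{a<n}\big(\omega(a)-\rho(n,a)\big),\qquad v_+=\min_{a<n}\big(\omega(a)+\rho(n,a)\big).
$$
Then $v_-\le v_+$ by (H1), and $A-k(n)\le k'(n)-A'$ by the first inequality in \eqref{eq-shape}. The definition of $\prec$ gives $A-k(n)\le v_+$ and $v_-\le k'(n)-A'$. Hence the intervals $[v_-,v_+]$ and $[A-k(n),k'(n)-A']$ have a common point $v$. The functional $\omega'$ provided by (H3) satisfies $k[\omega']\ge A$ and $k'[-\omega']\ge A'$.

(b) If $(k,q)$ satisfies (T1), then $k[\omega]\ge\omega(y)+\rho(y,q)/L$ for all $\omega$. So $(k,q)$ is compatible with every test with which $\tau_y$ is compatible. It therefore suffices to consider derived tests and the tests $\tau_y$. For $y<n$, the test $\tau_y$ is derived from its restriction to $F_{n-1}$; when $n$ is prescribed, take $b=y$ in the definition of $\prec$. Finally, $\tau_n$ is compatible with itself. Now apply (a) and the hypothesis.
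\end{proof}

We can now carry out both kinds of steps.

\begin{lemma}\label{lemma-prescribed}
Let a consistent history on $F_{n-1}$ and $p_n\in\CC_0\setminus\{p_0,\dots,p_{n-1}\}$ be given. Then $\rho$ can be extended so as to give a consistent history on $F_n$ in which $n$ is prescribed.
\end{lemma}

\begin{proof}
For a test $(k,q)$ of order $n-1$ put
$$
\Delta(k)=\max_{\omega\in\Omega}\big(k[\omega]-\omega(p_n)\big);
$$
the maximum exists because $Q$ is compact. Taking $\omega=\delta_0$ gives $\Delta(k)\ge\min k$. By \eqref{eq-shape} we have $k[\omega]\ge\omega(q)-\theta^{-1}\min k$, so $\Delta(k)\ge\sigma(n,q)-\theta^{-1}\min k$. Together these give $(1+\theta^{-1})\Delta(k)\ge\sigma(n,q)$. For $q\in F_{n-1}$ define
$$
t_q=L\inf\{\Delta(k):(k,q)\text{ is a test of order }n-1\}.
$$
This is finite because $\tau_q$ is a test, and $0<\sigma(n,q)\le\eps t_q$ by the choice of $L$. Consistency gives $t_q+t_{q'}\ge\rho(q,q')$. Therefore
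$$
\rho(n,a):=\min_{q<n}\big(t_q+\rho(q,a)\big)
$$
is a Kat\v{e}tov function on $F_{n-1}$, and it dominates $\sigma(n,\cdot)$. If $b$ attains this minimum, then
$$
\rho(n,a)\le\rho(n,b)+\rho(b,a)\le t_b+\rho(b,a)=\rho(n,a).
$$
So $\rho(n,b)=t_b$, and $b$ is a step from $n$ towards $a$. We have obtained a history on $F_n$.

Let $(k,q)$ be derived from $(k_0,q_0)$, and let $\omega$ attain $\Delta(k_0)$. By \eqref{eq-prescribed-monotone},
$$
k[\omega]-\omega(n)\ge\Delta(k_0)+\frac{\rho(q,q_0)}L\ge\frac{t_{q_0}+\rho(q_0,q)}L\ge\frac{\rho(n,q)}L .
$$
Thus $(k,q)$ is compatible with $\tau_n$, and Lemma \ref{lemma-propagation} applies.
\end{proof}

\begin{lemma}\label{lemma-free}
Let a consistent history on $F_{n-1}$ and a Kat\v{e}tov function $\kappa$ on $(F_{n-1},\rho)$ be given, and put $\rho(n,\cdot)=\kappa$. Then some $p_n\in\CC_0$ gives a consistent history on $F_n$ in which $n$ is free.
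\end{lemma}

\begin{proof}
Let $f_-=\max_{a<n}(p_a-\kappa(a))$ and $f_+=\min_{a<n}(p_a+\kappa(a))$, computed pointwise on $Q$. By (H1) we have $f_-\le f_+$, and clearly $f_-(0)<0<f_+(0)$. Choose $R\ge\max\{\n{f_-},\n{f_+}\}$ and a coordinate $\nu$ on which none of $p_0,\dots,p_{n-1}$ depends. Define
$$
p_n(t)=\max\big\{f_-(t),\ \min\{f_+(t),Rt_\nu\}\big\}.
$$
Then $p_n\in\CC_0$, and (H1) holds because $f_-\le p_n\le f_+$. By changing only $t_\nu$ we can give $p_n(t)$ any value in $[f_-(t),f_+(t)]$, which is (H3). So we have a history on $F_n$.

By Lemma \ref{lemma-propagation}, it remains to show that $\tau_n$ is a derived test. Take $j$, $y$, $k_i$ and $\alpha_i$ from Proposition \ref{prop-descent}, and $q_i$, $r_i$ from the beginning of its proof. Recall that $\rho(n,q_i)\le r_i<2\alpha_i$. Put $\tilde k_i=k_i-3r_i/L$. We claim that $(\tilde k_i,q_i)$ is a test of order $i$ for $j\le i<n$.

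We first check \eqref{eq-shape}, using part (b) of the proposition. Since $3r_i/L\le\gamma\alpha_i/2$, we have $\min\tilde k_i\ge\gamma\alpha_i/2$. Hence
$$
\tilde k_i\ge\sigma(\cdot,q_i)-(\Gamma+3)\alpha_i\ge\sigma(\cdot,q_i)-\theta^{-1}\min\tilde k_i .
$$
If $\rho(n,a)\le2\Gamma\alpha_i$, then $\rho(a,q_i)/L\le(2\Gamma+2)\alpha_i/L\le\gamma\alpha_i/2\le\tilde k_i(a)$. Otherwise
$$
k_i(a)\ge\frac{\theta^2}2\rho(n,a)\ge\frac{2\rho(n,a)}L\ge\frac{\rho(a,q_i)+3r_i}L .
$$
This proves \eqref{eq-shape}.

By part (c), $\tilde k_j\ge\sigma(\cdot,y)+\gamma\alpha_j/2$ and $\rho(y,q_j)\le(\Gamma+2)\alpha_j$. So $(\tilde k_j,q_j)$ satisfies (T1). For $j<i<n$, part (a) and \eqref{eq-nested} give
$$
\tilde k_{i-1}+\rho(q_i,q_{i-1})/L\le k_{i-1}-3r_i/L\prec\tilde k_i .
$$
The claim follows by induction on $i$. Finally, $\tilde k_{n-1}+\rho(n,q_{n-1})/L\le k_{n-1}\le\rho(n,\cdot)$ on $F_{n-1}$. As $n$ is free, this says that $\tau_n$ is derived from $(\tilde k_{n-1},q_{n-1})$.
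\end{proof}

\begin{proposition}\label{prop-remetrize}
There is a metric on $\CC$, Lipschitz equivalent to the norm metric, for which $\CC$ is isometric to $\U$.
\end{proposition}

\begin{proof}
Fix a sequence in $\CC_0$ that is dense in $\CC$. Fix also a list of all positive rational-valued functions on nonempty finite subsets of $\N$, in which each appears infinitely often. Starting from the history on $F_0$, go through the two lists alternately.

If the current element of $\CC_0$ has not been used yet, add it by Lemma \ref{lemma-prescribed}. If the current rational-valued function $\kappa$ is a Kat\v{e}tov function for $\rho$ on a set of indices already constructed, apply Lemma \ref{lemma-free} to $\hat\kappa$. In the other cases do nothing.

We obtain a dense sequence $(p_a)$ in $\CC$ and a metric $\rho$ on $\N$ which, by \eqref{eq-bilip}, satisfy
$$
\n{p_a-p_b}\le\rho(a,b)\le L\n{p_a-p_b}\qquad(a,b\in\N).
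$$
The completion of $(\N,\rho)$ is isometric to $\U$ by Lemma \ref{lemma-Urysohn}, and $a\mapsto p_a$ extends to a Lipschitz isomorphism from it onto $\CC$.
\end{proof}

\section{Lipschitz isomorphisms of Lindenstrauss spaces}

Putting the two constructions together gives the factor theorem announced in the introduction.

\begin{theorem}\label{thm-factor}
If $M$ is a complete, separable and finitely hyperconvex metric space, then $M\times C[0,1]\sim C[0,1]$.
\end{theorem}

\begin{proof}
The space $\CC$ is isomorphic to $C[0,1]$. So Proposition \ref{prop-remetrize} and Theorem \ref{thm-Urysohn-factor} give $M\times C[0,1]\sim M\times\U\sim\U\sim C[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Part (a) is Theorem \ref{thm-factor} with $M=X$.

Suppose that $X^*$ is nonseparable. By a theorem of Lazar and Lindenstrauss \cite{LL}, a separable Lindenstrauss space with nonseparable dual contains a complemented copy of the space of continuous functions on the Cantor set. That space is isomorphic to $C[0,1]$ and to its own square. Hence $X$ is linearly isomorphic to $X\oplus C[0,1]$, and (a) gives $X\sim C[0,1]$.

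Conversely, being an Asplund space is invariant under Lipschitz isomorphisms (see \cite{BL} and \cite[Table 4]{GLZ}). A separable space is Asplund exactly when its dual is separable, so $X\sim C[0,1]$ forces $X^*$ to be nonseparable.
\end{proof}

\begin{corollary}\label{cor-Gurarii}
The Gurari\u{\i} space $\G$ is Lipschitz isomorphic to $C[0,1]$, but it is not isomorphic to a complemented subspace of any $C(K)$ space. In particular, $C[0,1]$ is determined neither by its Lipschitz structure nor by its uniform structure.
\end{corollary}

\begin{proof}
The space $\G$ is a separable Lindenstrauss space, and it contains a complemented copy of every separable Lindenstrauss space \cite{Wojtaszczyk}. So $\G^*$ is nonseparable, and Theorem \ref{thm-main} applies. By \cite{BL72}, some isometric predual of $\ell_1$ is not isomorphic to a complemented subspace of any $C(K)$ space. The same is then true of $\G$.
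\end{proof}

Uniformly homeomorphic Banach spaces have Lipschitz isomorphic ultrapowers \cite{HM}. The conclusion cannot be improved to a linear isomorphism, even if the spaces are separable and Lipschitz isomorphic to begin with.

\begin{corollary}
The spaces $\G$ and $C[0,1]$ are Lipschitz isomorphic, but no ultrapower of one is linearly isomorphic to an ultrapower of the other.
\end{corollary}

\begin{proof}
Every ultrapower of $C[0,1]$ is a $C(K)$ space, whereas no ultrapower of $\G$ is isomorphic to a complemented subspace of a $C(K)$ space \cite{ACCGM}.
\end{proof}

We end with an application to pairs. Following \cite{CD}, two pairs $(X_1,X_2)$ and $(Y_1,Y_2)$, each consisting of a Banach space and a closed subspace, are \emph{simultaneously Lipschitz isomorphic} if some Lipschitz isomorphism $X_1\to Y_1$ maps $X_2$ onto $Y_2$. By the Ando--Choi--Effros theorem \cite[Thm.~II.2.1]{HWW}, a Lindenstrauss space that is an $M$-ideal in a separable space is complemented in it. In the Lipschitz category the $M$-ideal hypothesis can be dropped, at the cost of adding a copy of $C[0,1]$.

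\begin{corollary}\label{cor-pairs}
Let $J$ be a separable Lindenstrauss subspace of a Banach space $X$. There is a Lipschitz isomorphism
$$
T:X\oplus C[0,1]\to J\oplus X\oplus C[0,1]
$$
such that $T(x,0)=(x,0,0)$ for all $x\in J$. Thus $(X\oplus C[0,1],J)$ is simultaneously Lipschitz isomorphic to a pair whose subspace is complemented.
\end{corollary}

\begin{proof}
By Theorem \ref{thm-main} there is a Lipschitz isomorphism $\Phi=(\Phi_1,\Phi_2):C[0,1]\to J\oplus C[0,1]$, and we may assume that $\Phi(0)=0$. The space $C[0,1]$ is an absolute Lipschitz retract \cite[Thm.~1.6]{BL}, hence so is $J$. Let $r:X\to J$ be a Lipschitz retraction. We use the familiar composition of two shears that goes back to Klee:
$$
T(x,f)=\big(r(x)+\Phi_1(f),\ x-r(x)-\Phi_1(f),\ \Phi_2(f)\big).
$$
This map is Lipschitz and has the required values on $J$. Its inverse is the Lipschitz map $(u,w,g)\mapsto\big(u+w,\ \Phi^{-1}(u-r(u+w),g)\big)$.
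\end{proof}

\begin{remark}
Apply Corollary \ref{cor-pairs} to an isometric copy of $\G$ in $C[0,1]$, and then use Corollary \ref{cor-Gurarii} on the first summand. Since finite powers of $C[0,1]$ are isomorphic to $C[0,1]$, we obtain a Lipschitz automorphism of $C[0,1]$ that carries an uncomplemented closed subspace onto a complemented one.
\end{remark}

\begin{remark}
If $M\times C[0,1]\sim C[0,1]$, then $M$ is a separable absolute Lipschitz retract. We do not know whether this necessary condition can replace finite hyperconvexity in Theorem \ref{thm-factor}. We also do not know whether every Lindenstrauss space with separable dual is Lipschitz isomorphic to a $C(K)$ space.
\end{remark}

\end{document}
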